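# Weighted Min-Cut in Deterministic Logarithmic Space

Claude

*Autonomous unpublished manuscript*

## Abstract

Finding a minimum-weight cut (min-cut) of an undirected graph is at least as hard as testing whether the graph is connected. In distributed networks, randomized algorithms compute the min-cut at the cost of a connectivity test, up to polylogarithmic factors [Dory, Efron, Mukhopadhyay, Nanongkai, STOC'21]. For space and for parallel time, these factors are the whole question. Connectivity is in deterministic logarithmic space [Reingold, STOC'05], whereas min-cut has been known to be in $\mathsf{NC}$ [Karger, Motwani, STOC'94].

We show that an exact min-cut of a graph with arbitrary binary weights can be found in deterministic logarithmic space. Min-cut is therefore $\mathsf L$-complete, and its deterministic parallel time on an EREW PRAM is logarithmic, which is optimal. More generally, all $k$-way cuts within a factor $\alpha$ of the minimum can be listed in space $O(\alpha k\log N)$ on inputs of length $N$. The main step is to show that a graph-independent sampler with a logarithmic seed can avoid one small cut while hitting all of the exponentially many cuts inside the well-connected pieces that remain.

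## 1 Introduction

**Min-cut.** Let $G=(V,E,w)$ be an undirected graph with $n$ vertices, $m$ edges and positive integer weights. A *$k$-cut* is a partition of $V$ into $k$ nonempty sides. Its weight is the total weight of the edges joining different sides. We write $\lambda_k$ for the least weight of a $k$-cut. The min-cut problem is the case $k=2$. Throughout, $N$ is the length of the input in bits.

**Min-cut versus connectivity.** A graph is disconnected exactly when $\lambda_2=0$, so the best one can hope for is to compute the min-cut at the price of connectivity. Dory, Efron, Mukhopadhyay and Nanongkai [DEMN21] achieved this in the CONGEST model. Their $\tilde O(\sqrt n+D)$-round algorithm, for networks of diameter $D$, nearly matches the lower bound for verifying that a subgraph is connected [DHK+11]. Ghaffari and Zuzic [GZ22] then reduced min-cut to polylogarithmically many steps of contraction and aggregation.

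Both results use randomness and lose polylogarithmic factors. We ask whether the two problems are equivalent without either concession. Since connectivity is complete for the class $\mathsf L$ of deterministic logarithmic space [CM87, Rei08], the question is whether min-cut belongs to $\mathsf L$. Its closest relatives are not expected to: minimum $s$–$t$ cut is $\mathsf P$-complete [GSS82], and directed min-cut contains the $\mathsf{NL}$-complete problem of strong connectivity.

**Previous works.** Karger's contraction algorithm [Kar93] put min-cut in $\mathsf{RNC}$. It reduces min-cut to connectivity, but it must reread its random choices, so it does not directly give even a randomized logarithmic-space algorithm. Nanongkai and Scquizzato [NS22] showed that min-cut and connectivity are equivalent in the randomized massively parallel computation (MPC) model with polynomially many machines.

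The closest earlier work is the $\mathsf{NC}$ algorithm of Karger and Motwani [KM97], which also handles $k$-cuts and near-minimum cuts. It combines pairwise independence with an expander walk to isolate a min-cut from the polynomially many other near-minimum cuts. It then finds the isolated cut with a $(2+\epsilon)$-approximation algorithm. That algorithm has polylogarithmically many dependent stages, so the resulting space bound is polylogarithmic.

Later deterministic algorithms address sequential time [Li21, HLRW24, GH26] and cut queries [Lee26, KM26]. To our knowledge, min-cut was not known to be in $\mathsf L$, even for unweighted graphs.

| Authors | Problem | Type | Complexity |
|---|---|---|---|
| [Kar93] | weighted min-cut | randomized | $\mathsf{RNC}$ |
| [KM97] | weighted min-cut | deterministic | $\mathsf{NC}$, polylogarithmic space |
| [Rei08] | connectivity | deterministic | $O(\log N)$ space |
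| [Rei08] with enumeration | unweighted min-cut | deterministic | $O(\lambda_2\log N)$ space |
| Here | weighted min-cut | deterministic | $O(\log N)$ space |

**Our results.** We determine the complexity class of the problem.

**Theorem 1.1.** *A min-cut of an undirected graph with weights written in binary can be found deterministically in space $O(\log N)$. Deciding whether its weight is at most a given number is $\mathsf L$-complete under $\mathsf{NC}^1$ reductions.*

The algorithm is a special case of the following one.

**Theorem 1.2.** *Let $2\le k\le n$ and $\alpha\ge1$ be integers. A minimum $k$-cut can be found deterministically in space $O(k\log N)$. If $\lambda_k>0$, all $k$-cuts of weight at most $\alpha\lambda_k$ can be listed, each once, in space $O(\alpha k\log N)$.*

The bound for listing is tight (Section 8.2). Theorem 1.1 also settles the parallel time of min-cut.

**Corollary 1.3.** *A weighted min-cut can be found deterministically:*

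1. *in $O(\log N)$ time on an EREW PRAM with polynomially many processors, which is optimal;*
2. *in $O(\log N)$ MPC rounds with polynomially many machines of memory $N^\epsilon$, for every fixed $\epsilon>0$, which is optimal under the one-cycle versus two-cycles conjecture.*

The polynomials are large. We do not improve the sequential running time or the CONGEST round complexity of min-cut.

Our main technical result concerns edge sampling. We say that an edge set $F$ *spans* a multigraph $H$ if $F\cap E(H)$ contains a spanning tree of every component of $H$. A single vertex counts as $\kappa$-edge-connected for every $\kappa$.

**Theorem 1.4.** *For all positive integers $M,\kappa,a$ there is a family of sets $F_z\subseteq[M]$, indexed by seeds $z$ of $O(a\log(2a\kappa M))$ bits, with the following properties.*

1. *Given $M,\kappa,a,z$ and $e$, one can decide whether $e\in F_z$ in space $O(a\log(2a\kappa M))$.*
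2. *Let $H$ be a multigraph with $E(H)\subseteq[M]$ whose components are $\kappa$-edge-connected. Let $C\subseteq[M]\setminus E(H)$ satisfy $|C|\le a\kappa$. Then some $F_z$ is disjoint from $C$ and spans $H$.*

The family is essentially the one used by Karger and Motwani. The new part is the guarantee that it spans $H$, which lets one connectivity computation replace their approximation algorithm. A union bound over cuts does not give this guarantee, because there are exponentially many cuts and, for fixed $a$, only polynomially many seeds. We use three lemmas instead.

- *Balancing lemma.* The edges of a $\kappa$-edge-connected graph can be represented by vectors in isotropic position, each of squared length $O(1/\kappa)$. Such scalings are known from [Bar98, For02] and from maximum-entropy spanning trees [AGM+10], and we include a short proof. Analyzing bounded-independence edge sampling spectrally is due to Doron, Murtagh, Vadhan and Zuckerman [DMVZ20]. Putterman, Vadhan and Zaripov [PVZ26] combined it with a reweighting used only in the analysis, to show that logarithmic independence preserves connectivity.
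- *Projection walk lemma.* An expander walk can stay inside a prescribed set while the projections that it meets eliminate every direction of a vector space. This is an operator form of the hitting argument of [AKS87], in the spirit of the matrix expander Chernoff bound [GLSS18].
- *Splitting lemma.* Removing a near-minimum $k$-cut leaves few well-connected pieces. This uses the familiar process of repeatedly splitting along small cuts, as in [BK15].

## 2 Overview of the algorithm

We give every near-minimum cut a short name. From the name, the side of any vertex can be recomputed in small space. The algorithm then tries all names.

### 2.1 Simple example: Two clusters

Suppose that $G$ is unweighted, that its min-cut $C$ has $\kappa$ edges, and that both sides are $\kappa$-edge-connected. Call an edge set *safe* if it is disjoint from $C$. If a safe set $F$ spans $G-C$, then the two components of $(V,F)$ are the two sides. A seed for $F$ is then a name for the cut.

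Sample edges pairwise independently with probability about $1/(2\kappa)$. The sample is safe with probability at least $1/2$, and it has a seed of $O(\log n)$ bits. The union of $O(\log n)$ suitable safe samples spans $G-C$. This gives a name of $O(\log^2 n)$ bits.

Taking the seeds along an expander walk shortens the name to $O(\log n)$ bits. However, the usual analysis of such a walk concerns sets of seeds that are fixed in advance. Here, whether a seed merges many components depends on all the earlier seeds.

**(I) Replacing components by a vector space.** Give each edge of $G-C$ a vector in $\mathbb R^{n-2}$, so that an edge set spans $G-C$ exactly when its vectors span the space. For a seed $h$, let $R_h$ project onto the directions orthogonal to all sampled vectors. If the vectors are balanced, a second-moment calculation gives
$$\mathbb E[R_h\mid h\text{ is safe}]\preceq(1-\delta)I$$
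for a constant $\delta>0$. This single inequality describes progress from every possible current state.

**(II) Following the walk.** If the samples $h_0,\dots,h_t$ do not span $G-C$, their projections fix a common unit vector. In that case $\|R_{h_0}\cdots R_{h_t}\|_F^2\ge1$. The expectation of this quantity is governed by powers of one fixed linear operator, so the dependence on earlier seeds causes no difficulty. Conditioned on the whole walk being safe, the expectation is at most $n(1-\delta/2)^t$. Hence a safe spanning walk of length $O(\log n)$ exists.

The algorithm never computes the vectors or the projections.

### 2.2 The algorithm for general graphs

In general the sides of a min-cut are not well connected. The splitting lemma divides them into a constant number of pieces that are. We span each piece, and add a constant number of bits to the name to say which components belong together. Large weights are rounded when generating candidates, and candidates are compared using the original weights.

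**Organization.** Section 3 lists the tools that we cite. Sections 4 and 5 prove the balancing and projection walk lemmas. Section 6 proves Theorem 1.4. Section 7 treats splitting and rounding, and Section 8 gives the algorithm.

## 3 Preliminaries

### 3.1 The model

We use deterministic Turing machines with a read-only input, a write-only output and a work tape. Space refers to the work tape. The input lists the vertices $1,\dots,n$ and the weighted edges, so $n,m\le N$. There are no loops. Intermediate graphs are never stored; an edge is recomputed whenever it is needed.

**Theorem 3.1 ([Rei08]).** *Whether two vertices of an undirected $n$-vertex graph are connected can be decided deterministically in space $O(\log n)$.*

If adjacency can be recomputed in space $s$, the test therefore takes space $s+O(\log n)$.

**Observation 3.2.** *Consider two lists of $\mathrm{poly}(N)$ nonnegative integers with $\mathrm{poly}(N)$ bits each. If each bit can be computed in space $s$, the two sums can be compared in space $s+O(\log N)$.*

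*Proof.* Compute both sums from the least significant bit upwards. Keep only the two carries and the outcome at the latest position where the sums differed. ∎

### 3.2 Expanders

For an integer $Q\ge2$, let $\Gamma_Q$ be the 8-regular multigraph on $\mathbb Z_Q^2$ that joins $(x,y)$ to
$$(x\pm2y,\,y),\qquad (x\pm(2y+1),\,y),\qquad (x,\,y\pm2x),\qquad (x,\,y\pm(2x+1)).$$
Let $J$ denote the operator that replaces a function by its average.

**Theorem 3.3 (Margulis, Gabber–Galil; see [HLW06, Theorem 8.2]).** *The transition matrix $W_Q$ of the random walk on $\Gamma_Q$ satisfies $\|W_Q-J\|\le5\sqrt2/8$.*

Since $(5\sqrt2/8)^6<1/2$, we have $\|W_Q^{6b}-J\|\le2^{-b}$ for every integer $b\ge1$.

### 3.3 Useful notation

We write $\|\cdot\|$ for Euclidean and operator norms, and $\|\cdot\|_F$ for the Frobenius norm. The relation $A\preceq B$ means that $B-A$ is positive semidefinite. All projections are orthogonal.

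## 4 Balanced vectors for well-connected graphs

**Lemma 4.1 (Balancing lemma).** *Let $H$ be a multigraph with $c$ components, each $\kappa$-edge-connected, and let $r=|V(H)|-c$. There are vectors $v_e\in\mathbb R^r$, for $e\in E(H)$, such that:*

1. *a set $F\subseteq E(H)$ spans $H$ if and only if $\{v_e:e\in F\}$ spans $\mathbb R^r$;*
2. *$\sum_e v_ev_e^{\mathsf T}=I$;*
3. *$\|v_e\|^2\le4/\kappa$ for every $e$.*

*Proof.* Assume $r\ge1$, since otherwise there is nothing to prove. Choose a root in each component. Let $b_e\in\mathbb R^r$ be a signed incidence vector of $e$ with the root coordinates deleted. These vectors satisfy Property 1. For $y\in\mathbb R_{\ge0}^{E(H)}$, define
$$\Lambda(y)=\sum_e\exp(-y_e)\,b_eb_e^{\mathsf T},\qquad f(y)=\ln\det\Lambda(y)+\frac4\kappa\sum_ey_e .$$
The matrix $\Lambda(y)$ is positive definite, so $f$ is smooth.

We first show that $f$ attains its minimum. Let $T$ be a minimum spanning forest of $H$ for the weights $y$. Fix $\theta\ge0$ and delete the edges with $y_e>\theta$. Suppose a component breaks into $\ell\ge2$ pieces. By Kruskal's rule, exactly $\ell-1$ edges of $T$ were deleted from it. At least $\kappa$ edges leave each piece, so at least $\ell\kappa/2$ edges were deleted from the component in total. A component that does not break loses no edge of $T$. Hence
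$$|\{e\in T:y_e>\theta\}|\le\frac2\kappa\,|\{e\in E(H):y_e>\theta\}| .$$
Integrating over $\theta$ gives $\sum_{e\in T}y_e\le\frac2\kappa\sum_ey_e$.

By the weighted matrix-tree theorem, $\det\Lambda(y)$ is a sum of positive terms, one of which is $\exp(-\sum_{e\in T}y_e)$. Thus $f(y)\ge\frac2\kappa\sum_ey_e$, and $f$ has a minimizer $y^*$ on the nonnegative orthant.

Increasing a coordinate of $y^*$ is always feasible. Therefore
$$0\le\frac{\partial f}{\partial y_e}(y^*)=\frac4\kappa-\exp(-y_e^*)\,b_e^{\mathsf T}\Lambda(y^*)^{-1}b_e .$$
Put $v_e=\exp(-y_e^*/2)\,\Lambda(y^*)^{-1/2}b_e$. The last inequality is Property 3, and the definition of $\Lambda$ gives Property 2. Positive scalings and an invertible linear map preserve Property 1. ∎

## 5 Expander walks and projections

**Lemma 5.1 (Projection walk lemma).** *Let $\Omega$ be a finite set, let $S\subseteq\Omega$ have density $\sigma>0$, and let $0<\delta\le1$. For each $h\in\Omega$, let $R_h$ be a projection on $\mathbb R^r$. Let $W$ be a symmetric stochastic matrix on $\Omega$. Suppose that*
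$$\mathbb E_{h\in S}[R_h]\preceq(1-\delta)I\qquad\text{and}\qquad\|W-J\|\le\delta\sigma/4 .$$
*If $t$ is a positive even integer with $r(1-\delta/2)^t<1$, then there is a walk $h_0,\dots,h_t$ of positive probability under $W$ that stays in $S$ and satisfies*
$$\bigcap_{i=0}^t\operatorname{range}(R_{h_i})=\{0\}.$$

*Proof.* Choose $h_0$ uniformly and take $t$ steps according to $W$. Let $\mathcal E$ be the event that all $h_i$ lie in $S$. Inner products of functions on $\Omega$ are taken with respect to the uniform distribution.

**The probability of staying in $S$.** Let $D$ be multiplication by $\mathbf 1_S$, and let $u=\mathbf 1_S/\sqrt\sigma$, a unit vector. Then
$$\Pr[\mathcal E]=\sigma\langle u,(DWD)^tu\rangle .$$
Moreover,
$$\langle u,DWDu\rangle=\langle u,Wu\rangle\ge\sigma-\|W-J\|\ge\sigma(1-\delta/4).$$
The operator $DWD$ is symmetric, and $x\mapsto x^t$ is convex because $t$ is even. Jensen's inequality in an eigenbasis gives
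$$\Pr[\mathcal E]\ge\sigma^{t+1}(1-\delta/4)^t. \tag{1}$$

**The product of the projections.** Consider the space of functions $g:\Omega\to\mathbb R^{r\times r}$ with inner product
$$\langle g,g'\rangle=\mathbb E_h\operatorname{tr}\big(g(h)^{\mathsf T}g'(h)\big).$$
The operators $W$ and $J$ act on each matrix entry separately, so the bound on $\|W-J\|$ holds here too. Define
$$(\Pi g)(h)=\mathbf 1_S(h)\,R_h\,g(h)\,R_h .$$
This operator is self-adjoint and idempotent.

If $g$ is constant with value $X$, then
$$\|\Pi g\|^2\le\sigma\,\mathbb E_{h\in S}\|R_hX\|_F^2=\sigma\operatorname{tr}\big(X^{\mathsf T}\,\mathbb E_{h\in S}[R_h]\,X\big)\le\sigma(1-\delta)\|g\|^2 .$$
Since $J$ projects onto the constant functions, $\|\Pi J\Pi\|=\|\Pi J\|^2\le\sigma(1-\delta)$. It follows that
$$\|\Pi W\Pi\|\le\|\Pi J\Pi\|+\|W-J\|\le\sigma(1-3\delta/4).$$

Let $g_0$ be the constant function with value $I$. Then $\|\Pi g_0\|^2\le\sigma r$. Expanding the operators step by step shows that $\Pi(W\Pi)^tg_0$ is the function
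$$h_0\longmapsto\mathbb E\big[\mathbf 1_{\mathcal E}\,R_{h_0}\cdots R_{h_t}R_{h_t}\cdots R_{h_0}\;\big|\;h_0\big].$$
Taking its inner product with $g_0$ yields
$$\mathbb E\big[\mathbf 1_{\mathcal E}\,\|R_{h_0}\cdots R_{h_t}\|_F^2\big]=\langle\Pi g_0,(\Pi W\Pi)^t\,\Pi g_0\rangle\le r\,\sigma^{t+1}(1-3\delta/4)^t. \tag{2}$$

**Comparing the two bounds.** Divide (2) by (1), and use $1-3\delta/4\le(1-\delta/2)(1-\delta/4)$:
$$\mathbb E\big[\|R_{h_0}\cdots R_{h_t}\|_F^2\;\big|\;\mathcal E\big]\le r(1-\delta/2)^t<1 .$$
So for some walk in $S$ the product has Frobenius norm less than one. Such a product fixes no nonzero vector. It does fix every vector in the intersection of the ranges, so this intersection is $\{0\}$. ∎

## 6 The sampling procedure

This section proves Theorem 1.4.

### 6.1 The family

Let $q$ be the least prime with $q\ge\max\{M,2a\kappa\}$. By Bertrand's postulate, it is at most twice this maximum. Put $\tau=\lfloor q/(2a\kappa)\rfloor$ and $p=\tau/q$. Then
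$$\frac1{4a\kappa}\le p\le\frac1{2a\kappa}. \tag{3}$$
We build the family in three stages.

**Samples.** For $(x,y)\in\mathbb Z_q^2$, let
$$Y_{x,y}=\{e\in[M]:(xe+y)\bmod q<\tau\}.$$
The elements of $[M]$ are distinct modulo $q$. Hence, for uniform $(x,y)$, the events $e\in Y_{x,y}$ are pairwise independent and have probability $p$.

**Blocks.** Let $Q=q^a$ and $\Omega=\mathbb Z_Q^2$. Write the two coordinates of $h\in\Omega$ in base $q$, with digits $x_1,\dots,x_a$ and $y_1,\dots,y_a$. Define
$$B_h=\bigcup_{i=1}^aY_{x_i,y_i}.$$
For uniform $h$, this is a union of $a$ independent samples.

**Walks.** Let $W=W_Q^{6(a+10)}$ and $t=512\lceil\log_2(2M)\rceil$. A seed $z$ consists of a vertex $h_0\in\Omega$ and $6(a+10)t$ moves in $\Gamma_Q$. It describes a walk $h_0,\dots,h_t$ of $W$, and we set
$$F_z=\bigcup_{i=0}^tB_{h_i}.$$

A seed has $O(a\log q+at)=O(a\log(2a\kappa M))$ bits. To decide whether $e\in F_z$, follow the walk while storing only its current vertex, and test the $a$ samples at each $h_i$. All arithmetic is on numbers of $O(a\log q)$ bits, and $q$ can be found by trial division. This proves Property 1 of the theorem.

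### 6.2 A safe block makes progress in every direction

Fix $H$ and $C$ as in Property 2, and take the vectors $v_e\in\mathbb R^r$ of Lemma 4.1. A set is *safe* if it is disjoint from $C$. For $Y\subseteq[M]$, let $P(Y)$ be the projection onto the span of $\{v_e:e\in Y\cap E(H)\}$.

**Claim 6.1.** *A uniformly random sample $Y$ is safe with probability at least $1/2$, and*
$$\mathbb E[P(Y)\mid Y\text{ is safe}]\succeq\frac1{128a}I .$$

*Proof.* By (3) we have $p|C|\le1/2$, which gives the first statement. Let $\chi$ be the indicator that $Y$ is safe, and let
$$A=\sum_{e\in Y\cap E(H)}v_ev_e^{\mathsf T}.$$

No edge $e$ of $H$ belongs to $C$. So pairwise independence gives
$$\Pr[e\in Y\text{ and }\chi=1]\ge p-p^2|C|\ge p/2 .$$
Hence $\mathbb E[\chi A]\succeq\frac p2I$. Pairwise independence, Lemma 4.1 and (3) also give
$$\mathbb E[\chi A^2]\preceq\mathbb E[A^2]=p^2I+(p-p^2)\sum_e\|v_e\|^2v_ev_e^{\mathsf T}\preceq\Big(p^2+\frac{4p}\kappa\Big)I\preceq\frac{8p}\kappa I .$$

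The matrix $P(Y)$ is the projection onto the range of $A$. For any $s>0$, the function $x\mapsto2sx-s^2x^2$ is at most one and vanishes at zero. Applying it to the eigenvalues of $A$ shows that $P(Y)\succeq2sA-s^2A^2$. With $s=\kappa/16$ we obtain
$$\mathbb E[\chi P(Y)]\succeq\Big(sp-\frac{8ps^2}\kappa\Big)I=\frac{p\kappa}{32}I\succeq\frac1{128a}I .$$
Dividing by $\Pr[\chi=1]\le1$ completes the proof. ∎

Let $S=\{h\in\Omega:B_h\text{ is safe}\}$ and $R_h=I-P(B_h)$.

**Claim 6.2.** *The set $S$ has density $\sigma\ge2^{-a}$, and $\mathbb E_{h\in S}[R_h]\preceq(1-\frac1{256})I$.*

*Proof.* A block is safe exactly when its samples $Y_1,\dots,Y_a$ are all safe. This gives the density bound. Conditioned on $h\in S$, the samples remain independent, and each has the conditional distribution in Claim 6.1.

Fix $x_0\in\mathbb R^r$ and put $x_i=(I-P(Y_i))x_{i-1}$. Since $Y_i$ is independent of $x_{i-1}$, Claim 6.1 gives
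$$\mathbb E_{h\in S}\|x_i\|^2\le\Big(1-\frac1{128a}\Big)\mathbb E_{h\in S}\|x_{i-1}\|^2 .$$
Also $R_hP(Y_i)=0$ for each $i$, so $R_hx_0=R_hx_a$. Therefore
$$\mathbb E_{h\in S}\|R_hx_0\|^2\le\mathbb E_{h\in S}\|x_a\|^2\le\exp(-1/128)\,\|x_0\|^2\le\Big(1-\frac1{256}\Big)\|x_0\|^2 .$$
The claim follows because $\|R_hx_0\|^2=x_0^{\mathsf T}R_hx_0$. ∎

### 6.3 Proof of Theorem 1.4

It remains to prove Property 2. Put $\delta=1/256$. Claim 6.2 gives the first hypothesis of Lemma 5.1. Theorem 3.3 gives the second:
$$\|W-J\|\le2^{-a-10}\le\delta\sigma/4 .$$
The integer $t$ is even. Since $r\le|E(H)|\le M$, we also have $r(1-\delta/2)^t\le M\exp(-t/512)<1$.

Let $z$ be a seed describing the walk supplied by the lemma. All its blocks are safe, so $F_z\cap C=\emptyset$. A vector orthogonal to every $v_e$ with $e\in F_z\cap E(H)$ lies in the range of every $R_{h_i}$, and is therefore zero. Thus these vectors span $\mathbb R^r$, and $F_z$ spans $H$ by Lemma 4.1. ∎

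## 7 Splitting and rounding

### 7.1 Splitting

**Lemma 7.1 (Splitting lemma).** *Let $G'$ be an unweighted multigraph in which every $k$-cut has at least $4k\kappa$ edges. Let $a\ge k$, and let $C$ be a set of at most $a\kappa$ edges. Then the vertices can be partitioned into at most $a$ parts, each inducing a $\kappa$-edge-connected subgraph of $G'-C$.*

*Proof.* Start with a single part. While some part induces a subgraph of $G'-C$ that has a cut with fewer than $\kappa$ edges, split the part along this cut. Suppose that the process ends with $\ell$ parts. At most $|C|+(\ell-1)\kappa$ edges of $G'$ join different parts.

Assume that $\ell>a$. Then fewer than $2\ell\kappa$ edges join different parts, so on average fewer than $4\kappa$ edges leave a part. Take the $k-1$ parts with the fewest leaving edges. Together with the union of the other parts, they form a $k$-cut with fewer than $4(k-1)\kappa$ edges. This is a contradiction. ∎

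### 7.2 Rounding

Assume $\lambda_k>0$, and from now on fix
$$\kappa=m,\qquad U=4km,\qquad M=mU,\qquad a=12\alpha k .$$
For $j\in\{0,\dots,N\}$, let $G_j$ be the unweighted multigraph with
$$u_j(e)=\min\big\{U,\ \lceil U\,w(e)/2^j\rceil\big\}$$
copies of each edge $e$. Number the edges of $G$ from $1$ to $m$. The $i$-th copy of edge $e$ receives the identifier $(e-1)U+i\in[M]$.

The value $u_j(e)$ is the least $u\le U$ with $u2^j\ge Uw(e)$, or $U$ if there is none. By Observation 3.2 it can be computed in space $O(\log N)$.

**Claim 7.2.** *Let $j$ satisfy $2^j\le\lambda_k<2^{j+1}$. Every $k$-cut has at least $4k\kappa$ edges in $G_j$. Every $k$-cut of weight at most $\alpha\lambda_k$ in $G$ has at most $a\kappa$ edges in $G_j$.*

*Proof.* If a $k$-cut contains an edge with $u_j(e)=U$, it has at least $U=4k\kappa$ edges in $G_j$. Otherwise it has at least $U\lambda_k/2^j\ge U$. For the second statement, the number of edges is at most
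$$U\alpha\lambda_k/2^j+m\le2\alpha U+m\le3\alpha U=a\kappa .\qquad∎$$

Such an index $j\in\{0,\dots,N\}$ exists, because the total weight is at most $2^N$.

## 8 The min-cut algorithm

### 8.1 A schematic algorithm

Use the family of Theorem 1.4 with the parameters of Section 7.2. For a scale $j$ and a seed $z$, let $G_{j,z}$ be the graph on $V$ consisting of the edges of $G$ that have a copy in $E(G_j)\cap F_z$. Number its components $1,\dots,\ell$ in the order of their smallest vertices.

A *name* is a triple $(j,z,\varphi)$ with $\varphi:[a]\to[k]$. It is *valid* if $\ell\le a$ and the values $1,\dots,k$ all occur in $\varphi(1),\dots,\varphi(\ell)$, with their first occurrences in increasing order. A valid name describes the $k$-cut that puts component $i$ on side $\varphi(i)$.

Under this convention the sides are numbered in the order of their smallest vertices. So two valid names describe the same partition exactly when they assign every vertex the same side.

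**Lemma 8.1.** *Every $k$-cut of weight at most $\alpha\lambda_k$ has a valid name.*

*Proof.* Take $j$ from Claim 7.2, and let $C$ be the set of edges of $G_j$ that cross the cut. By that claim, Lemma 7.1 applies to $G_j$ and $C$. Let $H$ be the union of the subgraphs of $G_j-C$ induced by the resulting parts. It has at most $a$ components, each $\kappa$-edge-connected, and $E(H)\cap C=\emptyset$.

Theorem 1.4 gives a seed $z$ such that $F_z$ spans $H$ and avoids $C$. Since $F_z$ spans $H$, the graph $G_{j,z}$ has at most $a$ components. Since $F_z$ avoids $C$, each component lies within one side of the cut. Number the sides by their smallest vertices, and let $\varphi$ send each component to its side. ∎

> **Algorithm 1: minimum and near-minimum $k$-cuts**
>
> 1. If $G$ has at least $k$ components, output its first $k-1$ components and the union of the others, and stop.
> 2. Go through all valid names in lexicographic order. Keep a name whose cut has the least weight in $G$. This cut is a minimum $k$-cut.
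> 3. To list the near-minimum cuts, go through the valid names again. Output the cut of a name if its weight is at most $\alpha$ times the minimum and no earlier valid name describes the same cut.

*Proof of Theorem 1.2.* Step 1 handles exactly the case $\lambda_k=0$. Otherwise, every valid name describes a $k$-cut, and Lemma 8.1 shows that all the required cuts occur. Weights are compared exactly, so the output is correct.

For the space bound, we may assume $\alpha\le n$. Otherwise there is enough space to enumerate all maps $V\to[k]$. Put $s=\alpha k\log N$. A name then has $O(s)$ bits. Each of the following operations takes space $O(s)$.

- *Testing adjacency in $G_{j,z}$.* Go through the copies of the relevant edges and apply Property 1 of Theorem 1.4.
- *Testing connectivity in $G_{j,z}$.* Apply Theorem 3.1 with this adjacency test.
- *Finding the number of a vertex's component.* A vertex is the smallest in its component if it is connected to no smaller vertex. Count such vertices up to the smallest vertex of the given component. The same method finds $\ell$, and hence tests validity.
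- *Comparing two cuts.* For equality, compare the sides of each vertex. For weights, apply Observation 3.2 to the lists of crossing edges. In Step 3, repeat the list of the minimum cut $\alpha$ times.

These operations are nested to constant depth, and the algorithm stores at most three names. Its total space is $O(s)$. To find one minimum $k$-cut, take $\alpha=1$. ∎

*Proof of Theorem 1.1.* Take $k=2$ and $\alpha=1$. The weight of the cut can be compared with a given number by Observation 3.2. For hardness, a graph is disconnected if and only if $\lambda_2\le0$. Undirected connectivity is $\mathsf L$-hard under $\mathsf{NC}^1$ reductions [CM87], and $\mathsf L$ is closed under complement. ∎

### 8.2 Parallel algorithms and optimality

*Proof of Corollary 1.3.* By Theorem 1.1, deciding the side of a given vertex in the output cut is a problem in $\mathsf L$. Every problem in $\mathsf L$ can be solved by a deterministic EREW PRAM in logarithmic time with polynomially many processors and memory cells [KR90]. Copy the input $n$ times and run this computation for all vertices at once.

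In the MPC model, assign each processor and each memory cell to its own machine. Accesses are exclusive, so a PRAM step takes $O(1)$ rounds.

For the PRAM lower bound, consider a path whose weights are $1$ or $2$. Its min-cut has weight $1$ exactly when some edge does. Computing this OR takes $\Omega(\log n)$ time even with concurrent reads [CDR86]. For MPC, the min-cut distinguishes one cycle from two disjoint cycles, and the conjecture states that this requires $\Omega(\log n)$ rounds (see [NS22]). ∎

**Tightness of the listing bound.** An unweighted $n$-cycle has $\lambda_k=k$. Deleting any $\alpha k$ edges leaves $\alpha k$ arcs in cyclic order. Assigning them to sides $1,\dots,k,1,\dots,k,\dots$ gives a $k$-cut crossed by exactly the deleted edges. The list therefore has at least $\binom n{\alpha k}$ entries.

A halting deterministic machine with space $s\ge\log N$ writes at most $2^{O(s)}$ symbols. For $\alpha k\le\sqrt n$, it follows that $s=\Omega(\alpha k\log N)$, matching Theorem 1.2.
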